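# The moduli space of curves has coherent cohomological dimension g − 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Looijenga's conjecture that the coherent cohomological dimension of $\mathcal M_g$ is $g-2$, and that of $\mathcal M_{g,n}$ is $g-1$ for $n\ge1$. We also prove a complementary vanishing theorem in low degrees. It follows that the tangent sheaf of $\mathcal M_g$ and the negative powers of the Hodge line bundle have cohomology only in degree $g-2$. In particular, the moduli stack of smooth curves of genus $g\geq 2$ is rigid if and only if $g\neq3$.

## 1. Introduction

We work over $\mathbb C$. The *coherent cohomological dimension* $\operatorname{cd}X$ of a variety or Deligne–Mumford stack $X$ is the largest $q$ such that $H^q(X,F)\ne0$ for some quasi-coherent (equivalently, coherent) algebraic sheaf $F$.

### Previous results

Hacking [Hac] proved that the compact stack $\overline{\mathcal M}_{g,n}$ is rigid. Extensions are due to Fantechi–Massarenti [FM] and Okawa–Sano [OS]. One of Hacking's motivations was the analogy with Mostow rigidity, which concerns the *open* quotient $\mathcal M_g$ of Teichmüller space. Its algebraic deformations are governed by the coherent cohomology of $\mathcal M_g$.

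The basic problem about that cohomology is a conjecture of Looijenga (see [FL] and [Mo, §1.1]): for $g\ge2$,
$$\operatorname{cd}\mathcal M_g=g-2,\qquad \operatorname{cd}\mathcal M_{g,n}=g-1\quad(n\ge1).$$
It is motivated by Diaz's bound on complete subvarieties [Di], Harer's computation of the virtual cohomological dimension [Har], and Looijenga's vanishing theorem for the tautological ring [Lo]. The following was known.

* The upper bound holds for $g\le5$ (Fontanari–Looijenga [FoL], Fontanari–Pascolutti [FoP]).
* The lower bound holds for all $g$ (Fullarton–Putman [FuP], Brendle–Broaddus–Putman [BBP]).
* The analytic analogue of $\operatorname{cd}\mathcal M_g$, the Dolbeault dimension, is at most $2g-2$ (Mondello [Mo]).

Upper bounds of the conjectured kind were announced in the preprints arXiv:math/9804078 and arXiv:1203.4548. The later papers [Mo, FuP, BBP] treat the problem as open, and we use nothing from those preprints.

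### New results

In the following statements $g\ge2$.

**Theorem A.** *Looijenga's conjecture holds: $\operatorname{cd}\mathcal M_g=g-2$, and $\operatorname{cd}\mathcal M_{g,n}=g-1$ for $n\ge1$. The same equalities hold for the coarse spaces and for all finite covers.*

Let $\psi_i$ be the cotangent line bundles and $\lambda$ the determinant of the Hodge bundle.

**Theorem B.**

1. *If $L$ is a nef line bundle on $\overline{\mathcal M}_g$, then*
$$H^q(\overline{\mathcal M}_g,L^{-1})\to H^q(\mathcal M_g,L^{-1})$$
*is bijective for $q<g-2$ and injective for $q=g-2$. If $L$ is also big, for example $L=\lambda^k$ with $k>0$, then $H^q(\mathcal M_g,L^{-1})=0$ for all $q\ne g-2$.*
2. *If $n\ge1$ and $L$ is nef on $\overline{\mathcal M}_{g,n}$, then $H^q(\mathcal M_{g,n},L^{-1}\otimes\psi_1^{-1})=0$ for all $q\neq g-1$.*

Part 1 is an analogue of the higher Koecher principle for Shimura varieties [La].

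**Theorem C.** *We have $H^q(\mathcal M_g,T_{\mathcal M_g})=0$ for all $q\ne g-2$. Thus $\mathcal M_g$ has no nontrivial infinitesimal deformations for $g\neq3$. In contrast, $H^1(\mathcal M_3,T_{\mathcal M_3})$ is infinite-dimensional. For $g\ge4$, every $\mathcal M_{g,n}$ is rigid.*

Let $\overline{\mathcal M}_{g,n}^{\le k}$ be the open substack of stable curves with at most $k$ components of geometric genus $0$.

**Corollary D.**

1. *We have $\operatorname{cd}\overline{\mathcal M}_{g,n}^{\le k}\le g-1+k$. In particular, the moduli stack of curves of compact type has $\operatorname{cd}\le 2g-3+n$.*
2. *If $\mathcal F$ is an algebraically constructible sheaf of $\mathbb Q$-vector spaces on $\mathcal M_g$, then $H^q(\mathcal M_g,\mathcal F)=0$ for $q>\dim\operatorname{Supp}\mathcal F+g-2$. The same holds on $\mathcal M_{g,n}$ with $g-1$ in place of $g-2$, and on $\overline{\mathcal M}^{\le k}_{g,n}$ with $g-1+k$.*

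These vanishing statements are predicted by conjectures of Looijenga and Roth–Vakil [RV]; see also [Ch]. We do not prove the stronger conjectures on affine covers and affine stratifications, nor the Dolbeault version of Theorem A.

### The idea

Following Diaz and Looijenga, we consider functions on a pointed curve $(C,p)$ whose only pole is at $p$, of order at most $d$. Up to scaling they form a $\mathbb P^{d-g}$-bundle over $\mathcal M_{g,1}$. It suffices to bound the cohomological dimension of this bundle by $d-1$. Counting branch points in $\mathbb C^*$ gives a stratification, but the classical strata are only known to be quasi-affine.

We enlarge the space by allowing singular curves, provided that the function vanishes at no node. The enlarged space is related by a proper correspondence to a space with $d$ *affine* layers. The correspondence contracts only the constant functions and the locus of singular curves.

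Nonvanishing at a node is an affine condition. Hence the contracted locus has cohomological dimension bounded *independently of $d$*. For large $d$, an excision lemma shows that the contraction is harmless.

The vanishing in low degrees is a separate induction on the genus. It builds on the negativity of the normal bundles of boundary strata, which Hacking used in codimension one.

## 2. An excision lemma

Schemes and stacks are separated and of finite type over $\mathbb C$, and stacks are Deligne–Mumford. We use three standard facts; see [Hart, §1] and [RV].

**(F1)** If $X\to Y$ is affine, then $\operatorname{cd}X\le\operatorname{cd}Y$, with equality for finite surjections. A stack and its coarse space have the same cohomological dimension.

**(F2)** A quasi-coherent sheaf supported on a closed subset $Z$ has no cohomology above degree $\operatorname{cd}Z$. For closed subsets, $\operatorname{cd}(Z_1\cup Z_2)=\max_i\operatorname{cd}Z_i$.

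**(F3)** If $X=X_0\supset X_1\supset\dots\supset X_m=\emptyset$ are closed subsets of a scheme and every $X_i\setminus X_{i+1}$ is affine, then $\operatorname{cd}X\le m-1$.

For (F3), let $j$ be the inclusion of $X\setminus X_1$. Then $j_*j^*F$ has no higher cohomology, and the kernel and cokernel of $F\to j_*j^*F$ are supported on $X_1$. Now use induction.

**Lemma 2.1.** *Let $P\xleftarrow{\mu}W\xrightarrow{\nu}Q$ be proper morphisms of quasi-projective schemes, with $\mu$ surjective. Let $Z\subset P$ be closed. Suppose that $\mu(\nu^{-1}(y))\setminus Z$ is finite for every closed point $y\in Q$. Then*
$$\operatorname{cd}P\le\max(\operatorname{cd}Q,\operatorname{cd}Z).$$

The proof uses the inverse systems from Deligne's construction of coherent cohomology with compact supports [De].

*Proof.* Replace $W$ by its image in $P\times Q$. Then $\nu$ is quasi-finite on $W\setminus\mu^{-1}(Z)$. Replace $Q$ by the Stein factorization of $\nu$, which does not increase $\operatorname{cd}Q$. By Zariski's main theorem [EGA, 4.4.1], there is a closed set $Z'\subset Q$ such that $\nu^{-1}(Z')=\mu^{-1}(Z)$ and $\nu$ is an isomorphism over $Q\setminus Z'$.

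Suppose that $q=\operatorname{cd}P$ exceeds both $\operatorname{cd}Q$ and $\operatorname{cd}Z$. Choose a coherent sheaf $F$ with $H^q(P,F)\ne0$ and with minimal support. After filtering $F$, we may assume that it is a sheaf on an integral closed subscheme $S$, with support $S$.

Let $G$ be $\mu^*F$ twisted by a high power of an ample bundle on $W$. Then $R^i\mu_*G=0$ for $i>0$, and $\mu^*\mu_*G\to G$ is onto. Hence $\mu_*G$ is an $\mathcal O_S$-module with support $S$.

A sufficiently ample twist of $\mathcal Hom(\mu_*G,F)$ is globally generated. So we may replace $G$ by a finite sum of copies of a twist of $G$ by a line bundle from $P$, and obtain a map $\mu_*G\to F$ that is onto at the generic point of $S$. Its cokernel has smaller support, and $H^q(P,-)$ is right exact. Therefore
$$H^q(P,\mu_*G)\ne0.\tag{1}$$

Let $J$ be the ideal of $\mu^{-1}(Z)$ and put $G_s=J^sG$. Call an inverse system *essentially zero* if each term receives the zero map from some later term. We claim that $\{R^ih_*G_s\}_s$ is essentially zero for $i>0$ and $h\in\{\mu,\nu\}$.

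Let $I$ be the ideal of $Z$ or of $Z'$, respectively. The coherent sheaf $R^ih_*G_s$ is supported on $V(I)$, so a power of $I$ kills it. By [EGA, 3.3.2], there is $t_0$ such that for $t\ge t_0$ the image of
$$R^ih_*(I^tG_s)\to R^ih_*G_s$$
lies in $I^{t-t_0}R^ih_*G_s$. This is zero for large $t$. Since $G_{s'}\subset I^tG_s$ for large $s'$, the claim follows.

The two Leray spectral sequences now give isomorphisms modulo essentially zero systems:
$$\{H^q(P,\mu_*G_s)\}\cong\{H^q(W,G_s)\}\cong\{H^q(Q,\nu_*G_s)\}=0.$$
So $H^q(P,\mu_*G_s)\to H^q(P,\mu_*G)$ is zero for large $s$. It is also onto, because $\mu_*G/\mu_*G_s$ is supported on $Z$ and $q>\operatorname{cd}Z$. This contradicts (1). ∎

## 3. The upper bound

**Theorem 3.1.** *For $g\ge2$, we have $\operatorname{cd}\mathcal M_{g,1}\le g-1$.*

Fix $d\ge3g$. Choose a finite surjection $B\to\overline{\mathcal M}_{g,1}$ from an integral projective variety [LMB, 16.6]. Let $(\mathcal C,p)\to B$ be the resulting family. Let $B^\circ$ be the locus of smooth curves and $\partial B$ its complement. The inclusion $B^\circ\to B$ is affine, because $\partial B$ is the support of an effective Cartier divisor.

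### 3.1. The space $P$

The functor $S\mapsto H^0(\mathcal C_S,\mathcal O(dp))$ is represented by a linear scheme $V$, affine over $B$ [EGA, 7.7.6]. Its points are pairs $(b,f)$, where $f$ is regular on $C_b\setminus p$ and has a pole of order at most $d$ at $p$.

Let $P'\subset V$ be the open set where $f\ne0$ and $f$ vanishes at no node of $C_b$. Such an $f$ has finitely many zeros, since every component of a singular fibre contains a node.

By Riemann–Roch, $P^\circ=P'|_{B^\circ}$ is the complement of the zero section in a vector bundle of rank $d-g+1$. Let $P$ be the closure of $P^\circ$ in $P'$. It is an integral quasi-projective variety. Put
$$Z=\{(b,f)\in P:\ b\in\partial B\ \text{ or }\ f\text{ is constant}\}.$$

**Lemma 3.2.** *The set $Z$ is closed, and $\operatorname{cd}Z\le3g-2$.*

*Proof.* The constant functions form a closed copy of $B\times\mathbb G_m$. Its cohomological dimension is at most $\dim B=3g-2$.

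The set $\partial B$ has dimension $3g-3$. By generic flatness, it has a filtration by closed subsets with at most $3g-2$ reduced layers $S$, such that $S$ is affine and the scheme of nodes is finite and flat over $S$.

The scheme $V|_S$ is affine. Inside it, $P'|_S$ is the nonvanishing locus of one regular function, namely the norm of the restriction of $f$ to the nodes. So $P|_S$ is affine. By (F3), $\operatorname{cd}(P|_{\partial B})\le3g-3$. Now apply (F2). ∎

### 3.2. Stable maps

Choose a projective compactification $\overline P$ of $P$ to which the map to $B$ extends. On a dense open subset of $P^\circ$ the pole has order exactly $d$. There $(C_b,p,f)$ defines a point of the proper stack $\overline{\mathcal M}_{g,1}(\mathbb P^1,d)$ of stable maps.

Take a finite cover of this stack by a projective scheme, pull it back to that open set, and close up a dominating component. We obtain:

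* an integral projective variety $\overline W$ with a surjection $\bar\mu:\overline W\to\overline P$;
* a family of stable maps $h_w:(E_w,p)\to\mathbb P^1$, for $w\in\overline W$, which on a dense open set $W_0$ is the pullback of the family $(C_b,p,f)$.

Set $W=\bar\mu^{-1}(P)$, and let $\mu:W\to P$ be the restriction of $\bar\mu$. It is proper and surjective.

Put $m=2g-2+2d$. By Fantechi–Pandharipande [FaP, Theorem 1], the branch divisor defines a morphism
$$\beta:\overline W\to\operatorname{Sym}^m\mathbb P^1.$$
Its value at $h:E\to\mathbb P^1$ is
$$\sum_A\operatorname{br}(h|_A)+\sum_{A'}(2g(A')-2)[h(A')]+2\sum_{x\text{ node}}[h(x)].\tag{2}$$
Here $A$ and $A'$ run over the noncontracted and the contracted components of the normalization of $E$. Forgetting $p$ and stabilizing does not change (2).

Consider a maximal connected contracted subcurve, of arithmetic genus $\gamma$, meeting the rest of $E$ in $\ell$ points. Together with its nodes it contributes $2\gamma-2+2\ell$ to (2). This is positive by stability, since there is only one marked point. So every connected component of the non-étale locus of $h$ contributes positively. In particular, $h_w$ is a finite unramified covering away from the support of $\beta(w)$.

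We study a closed point $w\in\overline W$ by choosing an *arc* through it. This means a map $\operatorname{Spec}R\to\overline W$, where $R$ is a discrete valuation ring with residue field $\mathbb C$, sending the closed point to $w$ and the generic point into $W_0$.

Over $R$ we have the stable map $h:\mathcal E\to\mathbb P^1$ and the stable pointed curve $\mathcal C_R$ pulled back from $B$. These are normal surfaces with the same generic fibre. Since $\overline{\mathcal M}_{g,1}$ is separated, $\mathcal C_R$ is the stabilization of $(\mathcal E,p)$. We write
$$\rho:\mathcal E\to\mathcal C_R,\qquad h=f\circ\rho,$$
where $f$ is a rational function on $\mathcal C_R$. Denote the special fibres by $E$ and $C$.

**Lemma 3.3.** *For every $w\in\overline W$, the set $h_w^{-1}(\infty)$ is connected and contains $p$.*

*Proof.* On $\mathcal E$, the divisor $h^*(\infty)$ is $dp$ plus a vertical divisor. A connected component of $h_w^{-1}(\infty)$ not containing $p$ would be the support of a connected component $D$ of this Cartier divisor. It is vertical and contracted by $h$, so $D^2=D\cdot h^*(\infty)=0$. By Zariski's lemma, its support is the whole special fibre. But that fibre contains $p$. ∎

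For a Zariski open subset $U$ of a proper nodal curve $E$, let $\widehat U$ be the proper nodal curve obtained by adding one smooth point at each puncture. If $U$ is connected, call the arithmetic genus of $\widehat U$ the *genus of $U$*.

In that case $\widehat U$ is a partial normalization of a connected subcurve of $E$. The dual graph shows that the genus is monotone under inclusion. It also shows that if $E$ is connected and $U$ has the same genus as $E$, then $\widehat U$ is a subcurve of $E$. The remaining components then form trees of smooth rational curves, each attached at a single point of $\widehat U\setminus U$.

**Lemma 3.4.** *A closed point $w\in\overline W$ lies in $W$ if and only if $h_w^{-1}(\mathbb C^*)$ has a connected component of genus $g$.*

*Proof.* Choose an arc through $w$. Then $\bar\mu(w)\in P$ if and only if $f$ extends to a section of $\mathcal O(dp)$ on $\mathcal C_R$ whose reduction is nonzero and vanishes at no node. By normality, this is equivalent to the following condition.

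$(\dagger)$ The function $f$ is a unit at every point of $C$ outside a finite set $S$ of smooth points of $C$.

If $(\dagger)$ holds, then $\rho^{-1}(C\setminus S)$ is a connected open subset of $h_w^{-1}(\mathbb C^*)$ of genus $g$. The component containing it has genus $g$.

Conversely, let $U$ be a component of $h_w^{-1}(\mathbb C^*)$ of genus $g$. Let $\sigma:E\to\widehat U$ contract the rational trees. Then
$$\sigma(h_w^{-1}\{0,\infty\})\subset\widehat U\setminus U,$$
which is a finite set of smooth points of $\widehat U$. By Lemma 3.3, $\sigma(h_w^{-1}(\infty))$ is the single point $p'=\sigma(p)$. Let $E_1$ be the component of $\widehat U$ containing $p'$.

On every other component of $\widehat U$, the map $h_w$ has no pole. It is therefore constant there, with value in $\mathbb C^*$. These components lie in $U$, so they carry neither $p$ nor any of the trees. Since $h_w$ is stable, they are stable components of $(\widehat U,p')$.

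There are now two cases. Either $(\widehat U,p')$ is stable, and it equals $(C,p)$. Or $E_1$ is a smooth rational curve meeting the rest of $\widehat U$ in one point, and stabilization contracts it to the marked point of $C$.

In both cases $S=\rho(h_w^{-1}\{0,\infty\})$ is a finite set of smooth points of $C$. Since $\rho_*\mathcal O_{\mathcal E}=\mathcal O_{\mathcal C_R}$, both $f$ and $1/f$ are regular at every point of $C\setminus S$. This is $(\dagger)$. ∎

### 3.3. The space $Q$

Let $\Lambda_{i,j}\subset\operatorname{Sym}^m\mathbb P^1$ be the set of divisors with multiplicity exactly $i$ at $0$ and exactly $j$ at $\infty$. It is isomorphic to $\operatorname{Sym}^{m-i-j}\mathbb C^*$, so it is affine.

**Lemma 3.5.** *The set $W\cap\beta^{-1}(\Lambda_{i,j})$ is open and closed in $\beta^{-1}(\Lambda_{i,j})$.*

*Proof.* It is Zariski open. So it suffices to show that the condition in Lemma 3.4 is locally constant on $\beta^{-1}(\Lambda_{i,j})$ in the classical topology.

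Let $\Omega$ be a small contractible neighbourhood of a point of $\beta^{-1}(\Lambda_{i,j})$, with its reduced structure. The multiplicities at $0$ and $\infty$ are constant on $\Omega$. Hence there is $\epsilon>0$ such that no $h_w$ with $w\in\Omega$ has a branch point in either punctured disc
$$0<|z|<\epsilon,\qquad 1/\epsilon<|z|<\infty.$$
Over the product of $\Omega$ with either punctured disc, the family is a finite unramified covering. It is therefore a disjoint union of standard coverings $(w,t)\mapsto(w,t^e)$.

Filling in the punctures gives a proper flat holomorphic family of possibly disconnected nodal curves over $\Omega$. Its fibres are the completions of the curves $h_w^{-1}(\mathbb C^*)$. In such a family, the number of connected components and their arithmetic genera are locally constant. ∎

**Lemma 3.6.** *For $w\in W$, the degree $k$ of the part of $\beta(w)$ lying in $\mathbb C^*$ satisfies $2g\le k\le2g+d-1$.*

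*Proof.* The multiplicity at $\infty$ is $d-1$ on $W_0$, so it is at least $d-1$ everywhere. This gives the upper bound.

Let $U$ be a component of $h_w^{-1}(\mathbb C^*)$ of genus $g$. The map $h_w$ is not constant on $U$, for otherwise $U$ would be open and closed in $E_w$. So $\widehat U\to\mathbb P^1$ is onto, and $U$ has $s\ge2$ punctures. By (2) and Riemann–Hurwitz, $U$ contributes $2g-2+s\ge2g$ to $k$. All other contributions are nonnegative. ∎

**Proposition 3.7.** *There is a proper morphism $\nu:W\to Q$ to a quasi-projective variety such that $\operatorname{cd}Q\le d-1$, and $\mu(\nu^{-1}(y))\setminus Z$ is finite for every closed point $y\in Q$.*

*Proof.* Let
$$\overline W\xrightarrow{\bar\nu}\overline Q\xrightarrow{\alpha}\operatorname{Sym}^m\mathbb P^1$$
be the Stein factorization of $\beta$. Each fibre of $\bar\nu$ is connected and lies in one $\beta^{-1}(\Lambda_{i,j})$. By Lemma 3.5, it is either contained in $W$ or disjoint from $W$. Thus $W=\bar\nu^{-1}(Q)$ for the open set
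$$Q=\overline Q\setminus\bar\nu(\overline W\setminus W).$$
The restriction $\nu:W\to Q$ is proper.

By Lemma 3.5 and the properness of $\bar\nu$, the set $Q\cap\alpha^{-1}(\Lambda_{i,j})$ is closed in $\alpha^{-1}(\Lambda_{i,j})$. It is therefore finite over $\Lambda_{i,j}$, hence affine.

Let $Q_k\subset Q$ be the closed set where the branch divisor has degree at most $k$ in $\mathbb C^*$. Then $Q_k\setminus Q_{k-1}$ is the disjoint union of the sets $Q\cap\alpha^{-1}(\Lambda_{i,j})$ with $i+j=m-k$. Each of these is closed in the union, by semicontinuity of the two multiplicities. So $Q_k\setminus Q_{k-1}$ is affine. By Lemma 3.6, at most $d$ of these layers are nonempty. Now (F3) gives $\operatorname{cd}Q\le d-1$.

Finally, suppose $\nu(w)=y$ and $\mu(w)=(b,f)\notin Z$. Then $C_b$ is smooth and $f$ is nonconstant. An arc through $w$ identifies $C_b$ with a component of $E_w$ on which $h_w=f$. So $f$ is a cover of $\mathbb P^1$ of degree at most $d$, branched only over the fixed finite set $\operatorname{Supp}\alpha(y)$, and $p$ is its unique pole.

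There are finitely many such triples $(C_b,p,f)$ up to isomorphism. Each comes from finitely many points of $P$, because $B\to\overline{\mathcal M}_{g,1}$ is finite and stable curves have finite automorphism groups. ∎

### 3.4. Proof of Theorem 3.1

Lemma 2.1, Lemma 3.2 and Proposition 3.7 give
$$\operatorname{cd}P\le\max(d-1,\,3g-2)=d-1.$$
The inclusion $P^\circ\to P$ is affine, so $\operatorname{cd}P^\circ\le d-1$.

The quotient $\Pi=P^\circ/\mathbb G_m$ is a $\mathbb P^{d-g}$-bundle $\tau:\Pi\to B^\circ$. The map $P^\circ\to\Pi$ is affine, and $\mathcal O_\Pi$ is a direct summand of the pushforward of $\mathcal O_{P^\circ}$. Hence $\operatorname{cd}\Pi\le d-1$.

For every coherent sheaf $F$ on $B^\circ$,
$$H^q(B^\circ,F)=H^{q+d-g}(\Pi,\tau^*F\otimes\omega_\tau).$$
This vanishes for $q>g-1$. By (F1), $\operatorname{cd}\mathcal M_{g,1}=\operatorname{cd}B^\circ\le g-1$. ∎

## 4. Vanishing in low degrees

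In this section pullbacks, pushforwards and tensor products are derived. We use the following standard facts.

* Each $\psi_i$ is nef and big on $\overline{\mathcal M}_{g,n}$ (Arakelov and Keel; see [Hac, §§3–4] and [Ke, §4]).
* The stratum of curves with dual graph $\Gamma$ is smooth, and its codimension is the number of edges. It has the finite étale cover $\mathcal M_\Gamma=\prod_v\mathcal M_{g_v,n_v}$. On this cover its normal bundle is $\bigoplus_\varepsilon(\psi_{\varepsilon'}\otimes\psi_{\varepsilon''})^{-1}$, where $\varepsilon',\varepsilon''$ are the two halves of the edge $\varepsilon$ [ACG, Chapters XII–XIII].
* The stack $\overline{\mathcal M}_{g,n}$ has a finite flat cover by a smooth projective variety [KV].

**Definition 4.1.** For a stack $S$ and an integer $a$, let $\mathsf{Neg}^a(S)$ be the class of $K\in D_{qc}(S)$ with the following property. For every morphism $u:Y\to S$ from a smooth projective variety, and every nef and big line bundle $N$ on $Y$,
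$$H^q(Y,u^*K\otimes N^{-1})=0\qquad\text{for }q<a+\dim Y.\tag{3}$$

Kawamata–Viehweg vanishing says that $\mathcal O_S\in\mathsf{Neg}^0(S)$. The classes decrease as $a$ increases. If $K\in\mathsf{Neg}^a$, then $K[-s]\in\mathsf{Neg}^{a+s}$.

The classes are preserved by pullback and by tensoring with the inverse of a nef line bundle. They are also closed under extensions, direct summands and homotopy colimits of sequences. We say that an object is *built from* some others if it is obtained from them by these last three operations.

Taking $Y$ to be a point shows that an object of $\mathsf{Neg}^a(\operatorname{Spec}\mathbb C)$ has no cohomology below degree $a$.

**Lemma 4.2.** *Let $K\in\mathsf{Neg}^a(X)$.*

1. *The vanishing (3) also holds if $Y$ is a projective variety with rational singularities, or the product of a smooth projective variety with some $\overline{\mathcal M}_{g,n}$.*
2. *Let $\pi:X\to S$ be a flat projective family of nodal curves. Then $\pi_*K\in\mathsf{Neg}^a(S)$. If $A$ is a nef and $\pi$-ample line bundle on $X$, then $\pi_*(K\otimes A^{-1})\in\mathsf{Neg}^{a+1}(S)$.*
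3. *If $\pi$ is a family of stable pointed curves and $\Sigma$ is the sum of its marked sections, then $\pi_*(K(*\Sigma))\in\mathsf{Neg}^a(S)$. Here $(*\Sigma)$ means that poles of any order along $\Sigma$ are allowed.*

*Proof.* (1) Let $r:Y'\to Y$ be a resolution in the first case, and a finite flat cover by a smooth projective variety in the second. Then $\mathcal O_Y$ is a summand of $r_*\mathcal O_{Y'}$. Apply the projection formula.

(2) Since $\pi$ is flat, $\pi_*$ commutes with base change. So we may assume that $S=Y$ is smooth and projective of dimension $t$. Fix a nef and big line bundle $N$ on $Y$.

Near a node, $X$ is étale locally given by $xy=\phi$ with $\phi$ a function on the base. The nodes where $\phi$ is identically zero form a closed subscheme $D$, finite and étale over $Y$. The normalization $\widetilde X\to X$ separates these nodes and is an isomorphism elsewhere.

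The remaining singularities, $xy=\phi$ with $\phi\ne0$, are rational. Indeed, restricting to a general smooth curve through the given point of $Y$ gives a surface with at worst an $A_k$ singularity, and Elkik's theorem on deformations of rational singularities applies [El].

There is an exact sequence
$$0\to\mathcal O_X\to\mathcal O_{\widetilde X}\to\eta\to0,$$
where $\eta$ is a line bundle of order at most $2$ on $D$. Let $M$ be either $\pi^*N$ or $A\otimes\pi^*N$. Then $M\otimes\eta^{-1}$ is nef and big on each component of $D$. Therefore
$$H^{q-1}(D,K|_D\otimes\eta\otimes M^{-1})=0\qquad\text{for } q\le a+t.$$
So it suffices to prove the required vanishing for $K\otimes M^{-1}$ on a resolution $X'$ of each component of $\widetilde X$.

If $M=A\otimes\pi^*N$, then $M$ is nef on $X'$, and $M^{t+1}\ge(t+1)\,A\cdot(\pi^*N)^t>0$. So (3) gives vanishing for $q<a+t+1$.

If $M=\pi^*N$, choose a smooth very ample divisor $H\subset X'$. Then $M(H)$ is ample, and $M$ is nef and big on each component of $H$. The sequence $0\to\mathcal O(-H)\to\mathcal O\to\mathcal O_H\to0$ gives vanishing for $q<a+t$.

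(3) For $s\ge1$, the quotient $\mathcal O(s\Sigma)/\mathcal O((s-1)\Sigma)$ is the sum of the bundles $\psi_i^{-s}$ on the sections $x_i$. So $\pi_*(K(*\Sigma))$ is built from $\pi_*K$ and the objects $x_i^*K\otimes\psi_i^{-s}$. All of these lie in $\mathsf{Neg}^a(S)$. ∎

Write $\int_XK$ for the pushforward to $S$ of the pullback of $K$ to $S\times X$. Its formation commutes with base change in $S$.

**Proposition 4.3.** *Let $S$ be a stack.*

*(a) Let $g\ge0$, $n\ge1$ and $2g-2+n>0$. If $K\in\mathsf{Neg}^a(S\times\overline{\mathcal M}_{g,n})$, then*
$$\int_{\mathcal M_{g,n}}K\otimes\psi_1^{-1}\in\mathsf{Neg}^{a+g-1}(S).$$

*(b) Let $g\ge2$. If $K\in\mathsf{Neg}^a(S\times\overline{\mathcal M}_g)$, then the cone of $\int_{\overline{\mathcal M}_g}K\to\int_{\mathcal M_g}K$ lies in $\mathsf{Neg}^{a+g-2}(S)$.*

*Proof.* We use induction on $g$, for all $S$ and $a$ simultaneously.

*Step 1: removing marked points.* Suppose $n\ge2$ and $(g,n)\ne(0,3)$. Let $\pi$ forget the last point, and let $\Sigma$ be the sum of its sections. Then $\mathcal M_{g,n}=\pi^{-1}(\mathcal M_{g,n-1})\setminus\Sigma$, and $\psi_1=\pi^*\psi_1$ on this open set. Hence
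$$\int_{\mathcal M_{g,n}}K\otimes\psi_1^{-1}=\int_{\mathcal M_{g,n-1}}\pi_*(K(*\Sigma))\otimes\psi_1^{-1}.$$
By Lemma 4.2(3), statement (a) reduces to the cases $(0,3)$ and $(g,1)$. The first is trivial, because $\mathcal M_{0,3}$ is a point.

For $n=1$, Lemma 4.2(1) applied to the nef and big bundles $N\boxtimes\psi_1$ gives
$$\int_{\overline{\mathcal M}_{g,1}}K\otimes\psi_1^{-1}\in\mathsf{Neg}^{a+3g-2}(S).\tag{4}$$

*Step 2: genus one.* Filter by the order of the pole at the boundary point of $\overline{\mathcal M}_{1,1}$. This shows that $\int_{\mathcal M_{1,1}}K\otimes\psi_1^{-1}$ is built from the object in (4) and the pullback of $K$ to $S\times\overline{\mathcal M}_{0,3}=S$. Both lie in $\mathsf{Neg}^a(S)$.

*Step 3: statement (a) in genera less than $g$ implies (b) in genus $g$.* Let $j_e:U_e\to\overline{\mathcal M}_g$ be the open substack of curves with at most $e$ nodes. Let $Z_e=U_e\setminus U_{e-1}$, with normal bundle $\mathcal N_e$.

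The local cohomology of $\mathcal O_{U_e}$ along $Z_e$ is concentrated in degree $e$. So the cone of $j_{e*}\mathcal O\to j_{e-1\,*}\mathcal O$ is
$$j_{e*}\mathcal H^e_{Z_e}(\mathcal O)[1-e].$$
The sheaf $\mathcal H^e_{Z_e}(\mathcal O)$ has an exhaustive increasing filtration with quotients $\det\mathcal N_e\otimes\operatorname{Sym}^s\mathcal N_e$, for $s\ge0$. A bundle on a stratum is a summand of the pushforward of its pullback to $\mathcal M_\Gamma$.

By the projection formula, the cone in (b) is therefore built from objects
$$\Big(\int_{\mathcal M_\Gamma}K\otimes\bigotimes_\varepsilon(\psi_{\varepsilon'}\otimes\psi_{\varepsilon''})^{-k_\varepsilon}\Big)[1-e],\qquad\text{all }k_\varepsilon\ge1,\tag{5}$$
where $\Gamma$ is a stable graph of genus $g$ with no legs and $e\ge1$ edges.

Every vertex $v$ of $\Gamma$ has $g_v<g$ and carries a half-edge. Reserve one factor $\psi^{-1}$ at each vertex. Absorb the other factors into the pullback of $K$ to $S\times\prod_v\overline{\mathcal M}_{g_v,n_v}$, which stays in $\mathsf{Neg}^a$.

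Now apply (a) one vertex at a time, including the compactified factors of the remaining vertices in the base. Since $\sum_v(g_v-1)+e=g-1$, the object (5) lies in $\mathsf{Neg}^{a'}(S)$ with
$$a'=a+\sum_v(g_v-1)+(e-1)=a+g-2.$$

*Step 4: statement (b) in genus $g$ implies (a) for $(g,1)$.* Let $\pi:\overline{\mathcal M}_{g,1}\to\overline{\mathcal M}_g$ be the universal curve. The bundle $\psi_1=\omega_\pi$ is nef and $\pi$-ample. By Lemma 4.2(2),
$$K'=\pi_*(K\otimes\psi_1^{-1})\in\mathsf{Neg}^{a+1}(S\times\overline{\mathcal M}_g).$$
By (b), the cone of $\int_{\overline{\mathcal M}_g}K'\to\int_{\mathcal M_g}K'$ lies in $\mathsf{Neg}^{a+g-1}(S)$. So does the source, by (4). Hence so does the target, which equals $\int_{\mathcal M_{g,1}}K\otimes\psi_1^{-1}$. ∎

## 5. Proofs of the main results

### Theorems A and B

For $n\ge1$, the map $\mathcal M_{g,n}\to\mathcal M_{g,1}$ is affine. So Theorem 3.1 gives $\operatorname{cd}\mathcal M_{g,n}\le g-1$.

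Let $\pi:\mathcal M_{g,1}\to\mathcal M_g$ be the universal curve and put $c=\operatorname{cd}\mathcal M_g$. The Leray spectral sequence gives $\operatorname{cd}\mathcal M_{g,1}\le c+1$, and
$$H^{c+1}(\mathcal M_{g,1},\pi^*F\otimes\omega_\pi)=H^c(\mathcal M_g,F)$$
for every coherent $F$. Hence $\operatorname{cd}\mathcal M_{g,1}=c+1$, and $c\le g-2$.

Take $S$ to be a point and $K=L^{-1}$ in Proposition 4.3. Part (b) gives the comparison statement in Theorem B(1). If $L$ is big, Lemma 4.2(1) then gives $H^q(\mathcal M_g,L^{-1})=0$ for $q<g-2$. Part (a) gives the vanishing in Theorem B(2) for $q<g-1$. The upper bounds just proved give the vanishing in higher degrees. This proves Theorem B.

The lower bounds in Theorem A are known [FuP, BBP], but they also follow at once. For $n\ge1$, let $A$ be the pullback of a very ample bundle on the coarse space of $\overline{\mathcal M}_{g,n}$, chosen so that $A\otimes\psi_1^{-1}$ is nef. A Koszul complex resolves $\mathcal O$ by finitely many sums of bundles $A^{-i}$ with $i\ge1$.

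If $\operatorname{cd}\mathcal M_{g,n}<g-1$, then by Theorem B(2) these bundles have no cohomology at all on $\mathcal M_{g,n}$. This would force $H^0(\mathcal M_{g,n},\mathcal O)=0$, which is false. So $\operatorname{cd}\mathcal M_{g,n}=g-1$, and $c=g-2$. Coarse spaces and finite covers are handled by (F1). ∎

### Theorem C

The Kodaira–Spencer isomorphism gives $T_{\mathcal M_g}=R^1\pi_*\psi_1^{-1}$, and $R^0\pi_*\psi_1^{-1}=0$. Thus
$$H^q(\mathcal M_g,T_{\mathcal M_g})=H^{q+1}(\mathcal M_{g,1},\psi_1^{-1}).$$
By Theorem B(2), this vanishes for $q\ne g-2$. For a smooth Deligne–Mumford stack, $H^1(T)$ classifies first-order deformations. Its vanishing implies that every deformation over an Artin local $\mathbb C$-algebra is trivial.

For $n\ge1$, let $\varphi:\mathcal M_{g,n}\to\mathcal M_g$ be the forgetful map. There is an exact sequence
$$0\to\bigoplus_i\psi_i^{-1}\to T_{\mathcal M_{g,n}}\to\varphi^*T_{\mathcal M_g}\to0.$$
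The left term has no cohomology below degree $g-1$. Repeated use of Lemma 4.2(2) and (3) shows that $R\varphi_*\mathcal O$ is the restriction of some $K\in\mathsf{Neg}^0(\overline{\mathcal M}_g)$. Hence
$$H^q(\mathcal M_{g,n},\varphi^*T_{\mathcal M_g})=H^{q+1}(\mathcal M_{g,1},\pi^*K\otimes\psi_1^{-1}).$$
By Proposition 4.3(a), this vanishes for $q<g-2$. So $H^1(T_{\mathcal M_{g,n}})=0$ for $g\ge4$.

Finally let $g=3$. The coarse space $M_3$ has complement of codimension $2$ in its Satake compactification, a projective variety of dimension $6$. A general curve of genus $3$ has no nontrivial automorphisms, so the pushforward of $T_{\mathcal M_3}$ to $M_3$ has rank $6$. Extend it to a coherent sheaf $\mathcal T$ on the compactification.

Five general hypersurfaces of degree $s$ cut out a complete curve $Y_s\subset M_3$. The Koszul complex gives
$$\chi(\mathcal T|_{Y_s})=\sum_{i=0}^5(-1)^i\binom5i\chi(\mathcal T(-is)).$$
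The Hilbert polynomial of $\mathcal T$ has degree $6$, and $\sum_i(-1)^i\binom5i i^6=-1800$. So this Euler characteristic tends to $-\infty$, and $h^1(\mathcal T|_{Y_s})\to\infty$.

Since $\operatorname{cd}M_3=1$, the group $H^1(\mathcal M_3,T_{\mathcal M_3})=H^1(M_3,\mathcal T)$ surjects onto every $H^1(Y_s,\mathcal T|_{Y_s})$. It is therefore infinite-dimensional. ∎

### Corollary D

(1) The coarse spaces of $\mathcal M_{0,n}$ and $\mathcal M_{1,n}$ are affine. Cohomological dimension is subadditive on products, by the Leray spectral sequence and (F1).

Consider a stratum $Z_\Gamma$ with $e$ edges and $k'\le k$ vertices of genus $0$. By Theorem A,
$$\operatorname{cd}Z_\Gamma\le\sum_v\max(g_v-1,0)=g-1-e+k'.$$
The stratum is étale locally cut out by $e$ equations. So the local cohomology sheaves of a quasi-coherent sheaf along it vanish above degree $e$. By (F2), cohomology with supports in $Z_\Gamma$ vanishes above degree $g-1+k'$. Adding the strata in order of increasing $e$ proves the bound.

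The dual graph of a curve of compact type is a tree with at most $g$ vertices of positive genus. By stability it has at most $g+n-2$ vertices of genus $0$. So the same argument gives the bound $2g-3+n$.

(2) Extend scalars to $\mathbb C$ and pull back to a finite flat cover by a smooth variety $X$. By the trace map, this is injective on cohomology. A constructible sheaf with support of dimension $s$ lies in perverse degrees at most $s$. So it suffices to show that a perverse sheaf on $X$ has no cohomology above degree $\operatorname{cd}X$.

By the Riemann–Hilbert correspondence and its compatibility with direct images [HTT, Chapter 7], this cohomology is computed by the algebraic de Rham complex of a regular holonomic $\mathcal D$-module. That complex lies in degrees $[-\dim X,0]$, and its terms are quasi-coherent. The hypercohomology spectral sequence gives the required vanishing. ∎
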